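\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cl}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\re}{Re}
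\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Conformal dimension and H\"older domains]{Conformal Dimension, H\"older Domains, and Quasiconformal Maps of the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kinneberg proved that uniformly perfect boundaries of planar John domains have conformal dimension $0$ or $1$, and suggested that boundaries of H\"older domains might have any conformal dimension between $1$ and $2$. We show that the boundary of every H\"older domain has conformal dimension at most $1$. In fact, quasiconformal maps of the sphere lower its Hausdorff dimension below $1+\e$. This fails under every weaker growth condition on the quasi-hyperbolic metric. The same method shows that the Ahlfors-regular conformal dimension of any compact, uniformly perfect planar set can be computed with quasiconformal maps of the plane. As an application we answer Kinneberg's question on the conformal dimensions of $\SLE_\kappa$ traces for $\kappa<4$.
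\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subsetneq\hat\C$ be a domain. It is called a H\"older domain if the quasi-hyperbolic distance from a base-point to $z$ is $O(\log(1/\dist(z,\partial\Omega)))$ near the boundary. Quasi-disks and John domains are examples. So are the Fatou components of Collet--Eckmann maps \cite{GS} and the domains produced by $\SLE_\kappa$ for $\kappa\ne4$ \cite{RS}, which need not be John domains.

We study how far the dimension of $\partial\Omega$ can be lowered by a quasisymmetric map. This is measured by the conformal dimension $\Cdim$ and by its Ahlfors-regular variant $\Cdim_{\AR}\geq\Cdim$. Building on work of Carrasco \cite{CP13,CP14} and of Keith and Kleiner, Kinneberg \cite[Theorem 1.1]{Kin} proved that $\Cdim_{\AR}(\partial\Omega)\in\{0,1\}$ for John domains with uniformly perfect boundary. He also found a H\"older domain with $\Cdim_{\AR}(\partial\Omega)=2$, and he suspected that $\Cdim(\partial\Omega)$ takes every value in $(1,2)$ on H\"older domains. Our main result is that it takes none of them.

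\begin{theorem}\label{main}
Let $\Omega\subsetneq\hat\C$ be a H\"older domain and let $\e>0$. There is a quasiconformal homeomorphism $f$ of $\hat\C$ with $\dim_H f(\partial\Omega)\le1+\e$.
\end{theorem}

Neither connectedness nor uniform perfectness of $\partial\Omega$ is assumed. By Kovalev's theorem \cite{Kov} we get $\Cdim(\partial\Omega)\in\{0,1\}$, and the value is $1$ if $\partial\Omega$ contains a non-degenerate continuum. The growth condition cannot be relaxed at all. Write $k_\Omega$ for the quasi-hyperbolic metric and $\delta_\Omega$ for the distance to $\partial\Omega$.

\begin{theorem}\label{sharp}
Let $\psi\colon[0,\infty)\to[0,\infty)$ satisfy $\psi(t)/t\to\infty$ as $t\to\infty$, and let $1<D\le2$. There are a simply connected domain $\Omega$ with $\Cdim(\partial\Omega)=D$ and a point $z_0\in\Omega$ such that $k_\Omega(z_0,z)\le\psi(\log(1/\delta_\Omega(z)))$ for all $z\in\Omega$ close enough to $\partial\Omega$.
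\end{theorem}

The conformal dimension allows arbitrary metric spaces as targets, while the maps in Theorem \ref{main} are self-maps of the sphere. Whether planar targets suffice was left open in \cite[Section 4]{Kin} even for John domains. It was known for special sets, such as antenna sets \cite{BT} and the Sierpi\'nski gasket \cite{TW}. For the Ahlfors-regular conformal dimension we settle this in general. Here $\dim_A$ is the Assouad dimension.

\begin{theorem}\label{planar}
If $X\subset\C$ is compact, uniformly perfect, and has at least two points, then
$$\Cdim_{\AR}(X)=\inf\{\dim_A f(X): f\colon\C\to\C \text{ quasiconformal}\}.$$
\end{theorem}

\begin{corollary}
Let $f$ range over the quasiconformal homeomorphisms of $\hat\C$.
\begin{enumerate}
\item[(a)] If $\Omega$ is a John domain with uniformly perfect boundary, then $\inf_f\dim_Af(\partial\Omega)\le1$.
\item[(b)] If a Collet--Eckmann polynomial has connected Julia set $J$, then $\Cdim(J)=\inf_f\dim_Hf(J)=1$.
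\item[(c)] If $X$ is the standard Sierpi\'nski carpet, then $\Cdim(X)=\inf_f\dim_Hf(X)$.
\end{enumerate}
\end{corollary}

Part (a) combines Theorem \ref{planar} with Kinneberg's theorem, and (b) combines Theorem \ref{main} with \cite{GS}. Part (c) follows from Theorem \ref{planar} and Eriksson-Bique's result \cite{EB} that $\Cdim=\Cdim_{\AR}$ for the carpet.

Among random fractals, the conformal dimension is known for the Brownian graph \cite{BHL} and for the Brownian sphere and tree \cite{MiT1,MiT2}. We add the following, which answers \cite[Question 3]{Kin}.

\begin{theorem}\label{sle}
Let $0<\kappa<4$ and let $\Gamma$ be the chordal $\SLE_\kappa$ trace up to time $1$. Almost surely, $\Cdim(\Gamma)=1$ and $\Cdim_{\AR}(\Gamma)=2$.
\end{theorem}

The proofs pass through a property that we call $(p,q)$-thinness. Roughly, a set is thin if it can be covered locally by about $s^{-p}$ squares on whose union some cutoff function has Dirichlet energy about $s^{2-p}$. The proof of Theorem \ref{main} has two parts.

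\begin{theorem}\label{thinmap}
If $X\subset\C$ is $(p,q)$-thin and $d>q$, then there is a quasiconformal map $f\colon\C\to\C$ with $\dim_Hf(X)\le d$. If $X$ is uniformly $(p,q)$-thin, one can arrange that $\dim_Af(X)\le d$.
\end{theorem}

\begin{theorem}\label{accthin}
Every accessible compact set $X\subset\C$ is $(p,q)$-thin for all $1<p<q<2$.
\end{theorem}

Accessible sets are defined in Section \ref{background}, and they include boundaries of H\"older domains. In Section \ref{thinsec} we prove Theorems \ref{thinmap} and \ref{planar}. The main tool there is a variant of Schiffer's area-minimizing conformal map \cite{Sch}, which turns a bound on energy into a bound on area. Section \ref{holdersec} proves Theorem \ref{accthin}. It reroutes straight lines through the domain, an idea taken from the study of removable sets \cite{Jon,JS,Nta}. The general scheme of iterating a gain made on one block of scales follows \cite{KL,CP13}. Section \ref{examples} contains the proofs of Theorems \ref{sle} and \ref{sharp} and two questions.

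\section{Some definitions and background}\label{background}

For a compact metric space $X$, the number $\Cdim(X)$ is the infimum of $\dim_HY$ over all quasisymmetric images $Y$ of $X$. Restricting to Ahlfors regular $Y$ gives $\Cdim_{\AR}(X)$. We refer to \cite{Hei,MT} for these notions.

Let $X\subset\C$ be compact and uniformly perfect. Then $\Cdim_{\AR}(X)\le\dim_AX\le2$ by \cite[Theorem 14.16]{Hei}. The set $X$ is porous if, for some $c>0$, every disk of radius $r$ contains a point at distance at least $cr$ from $X$. If this fails, some weak tangent of $X$ contains a disk. As in \cite[Remark 6.1]{Kin}, it follows from \cite[Proposition 6.1.7]{MT} that
\begin{equation}\label{porous}
\Cdim_{\AR}(X)=2\quad\text{if $X$ is not porous.}
\end{equation}

\subsection{Squares and quasiconformal maps}
Dyadic squares are half-open. We write $\ell(Q)$ for the side of $Q$, $\lambda Q$ for its concentric dilate, and $|E|$ for area. A \emph{cover} of a set $Y$ is a finite family of disjoint dyadic squares, each meeting $Y$, whose union contains $Y$. The \emph{Whitney squares} of a bounded open set $V$ are the maximal dyadic squares $W$ with $9W\subset V$. A \emph{cutoff} for $W$ is a Lipschitz function $\chi\colon\C\to[0,1]$ equal to $1$ on $W$ and to $0$ off $3W$.

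A quasiconformal map of $\C$ is \emph{$K$-quasiconformal on $E$} if its dilatation is at most $K$ almost everywhere on $E$. We use the compactness of normalized $K$-quasiconformal maps, together with the following standard facts; see \cite{AIM}.
\begin{enumerate}
\item[(Q1)] If $f$ is $K$-quasiconformal on $3Q$, it is quasisymmetric on $\cl{2Q}$ with control function $C(K)\max\{t^K,t^{1/K}\}$.
\item[(Q2)] In that case $|f(E)|\le\omega(|E|/|Q|)(\diam f(Q))^2$ for $E\subset Q$, where $\omega$ depends only on $K$ and $\omega(a)\downarrow0$ as $a\downarrow0$.
\item[(Q3)] A quasiregular map of $\C$ of the form $cz+O(1/z)$ near $\infty$, with $c\neq0$, is a quasiconformal homeomorphism.
\end{enumerate}

\subsection{H\"older domains and accessible sets}
The metric $k_\Omega$ is the length metric with density $1/\delta_\Omega$, all distances being spherical. The domain $\Omega$ is a \emph{H\"older domain} if there are $z_0\in\Omega$ and $C_1,C_2>0$ with
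$$k_\Omega(z_0,z)\le C_1\log(1/\delta_\Omega(z))+C_2\qquad(z\in\Omega).$$

\begin{definition}
Let $X\subset\C$ be compact. The \emph{cost} of a path $\beta$ in $\C\setminus X$ is $\int_\beta|dz|/\dist(z,X)$. We call $X$ \emph{accessible} if there is $H\geq1$ such that, for all $x\in X$ and $n\ge1$, some path of cost at most $Hn$ joins $\cl B(x,2^{-n})$ to $\C\setminus B(x,1)$.
\end{definition}

\begin{lemma}\label{holderacc}
If $\Omega$ is a H\"older domain with base-point $\infty$, then $\partial\Omega$ is accessible.
\end{lemma}

\begin{proof}
Let $x\in\partial\Omega$. Let $\beta$ be a quasi-hyperbolic geodesic from $\infty$ to a point of $\Omega\cap B(x,2^{-n-1})$, parameterized by quasi-hyperbolic length. Its spherical speed at time $t$ is $\delta_\Omega(\beta(t))\le Ce^{-t/C_1}$, so its spherical length after time $t$ is at most $C'e^{-t/C_1}$. Hence $\beta$ enters $B(x,2^{-n})$ by time $C''n$. On $B(x,1)$ the spherical and Euclidean metrics are comparable, uniformly in $x$, so a sub-path of $\beta$ is as required.
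\end{proof}

A rotation of the sphere moves any base-point to $\infty$. Thus Theorem \ref{main} follows from Lemma \ref{holderacc} and Theorems \ref{thinmap} and \ref{accthin}.

\section{Thin sets}\label{thinsec}

Fix $1<p<q<2$ and put $\tau=2/(2-q)$. A \emph{weight} is a positive function $\Phi$ on the dyadic squares of side at most $1$ such that, for some $\gamma\geq0$ with $\gamma\tau<p-1$,
\begin{equation}\label{weight}
\Phi(Q)\le(\ell(Q')/\ell(Q))^\gamma\,\Phi(Q')\qquad\text{whenever }Q\subset Q'.
\end{equation}
If $\ell(Q)\le\ell(W)$, put $\Phi_W(Q)=\Phi(Q)/\Phi(Q')$, where $Q'\supset Q$ is the dyadic square of side $\ell(W)$. The weight will be used to discount the rare scales at which a H\"older boundary behaves badly.

\begin{definition}
A compact set $X\subset\C$ is \emph{$(p,q)$-thin} if there is a weight $\Phi$, bounded away from $0$ on the squares that meet $X$, such that the following hold for every dyadic $W$ with $\ell(W)\le1$. The constants $C(a)$, $L(s)$ and $C$ may not depend on $W$.
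\begin{enumerate}
\item[(T1)] For each $a>0$ there is a cover $\cP$ of $X\cap W$ by subsquares of $W$ with
$$\sum_{P\in\cP}|P|\le a|W|,\qquad\sum_{P\in\cP}\Phi_W(P)\le C(a).$$
\item[(T2)] For each $0<s\le1$ there are a cover $\cC$ of $X\cap5W$ by squares no larger than $W$ and an $L(s)/\ell(W)$-Lipschitz cutoff $\chi$ for $W$ with
$$\sum_{Q\in\cC}\Phi_W(Q)^\tau\le Cs^{-p},\qquad\int_{\bigcup_{Q\in\cC}3Q}|\nabla\chi|^2\le Cs^{2-p}.$$
\end{enumerate}
It is \emph{uniformly $(p,q)$-thin} if moreover $\Phi\equiv1$ and the squares of $\cP$ and $\cC$ have sides at least $c(a)\ell(W)$ and $c(s)\ell(W)$ respectively, with $c(a),c(s)>0$.
\end{definition}

Our cutoffs will come from the next observation.

\begin{lemma}\label{cutoff}
Let $\cC$ be a finite family of squares with sides in $[\ell_*,\ell(W)]$, and let $\rho\ge0$ be a bounded Borel function. Suppose that $\int_\beta\rho\,ds\ge1$ for every rectifiable path $\beta$ in $\cl{3W}\cap\bigcup_\cC5Q$ from $W$ to $\partial(3W)$. Then $W$ has a $(\sup\rho+1/\ell_*)$-Lipschitz cutoff $\chi$ with $|\nabla\chi|\le\rho$ almost everywhere on $\bigcup_\cC3Q$.
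\end{lemma}

\begin{proof}
Add $1/\ell_*$ to $\rho$ outside $\bigcup3Q$ and call the result $\rho'$. A path from $W$ to $\partial(3W)$ that does not stay in $\bigcup5Q$ has length at least $\ell_*$ outside $\bigcup3Q$. So every path from $W$ to $\partial(3W)$ has $\rho'$-length at least $1$. Take $\chi(z)=\max\{0,1-\inf_\beta\int_\beta\rho'\,ds\}$, with the infimum over paths from $W$ to $z$.
\end{proof}

\subsection{From energy to area}
Schiffer \cite{Sch} showed that the average of the horizontal and vertical slit maps of a domain is univalent and omits the largest possible area. The next lemma is a version with bounded dilatation. The positivity argument in its proof comes from the theory of linear families of quasiconformal maps; see \cite{AN,AJ}. Let $\D^*=\C\setminus\cl\D$.

\begin{lemma}\label{schiffer}
Let $U\subset\cl\D$ be measurable and $\eta>0$. Let $\chi\colon\cl\D\to\C$ be $L$-Lipschitz, with $\chi(z)=z$ on $\partial\D$ and $\int_U|\nabla\chi|^2\le\eta$. Then there is a $K(L,\eta)$-quasiconformal map $g(z)=z+O(1/z)$ of $\C$ such that $\db g=0$ almost everywhere on $U\cup\D^*$ and
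$$\int_U|\partial g|^2+\int_{\D^*}|g'-1|^2\le C\eta,$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\sigma=\min\{1,\eta/L^2\}$ on $\D\setminus U$ and $\sigma=1$ elsewhere. Then $\int_\D\sigma|\nabla\chi|^2\le C\eta$. Put $\nu=(1-\sigma)/(1+\sigma)$. Since the Beurling transform is an isometry of $L^2$, the contraction principle gives $W^{1,2}_{loc}$ solutions of
$$\db F_\pm=\pm\nu\,\cl{\partial F_\pm},\qquad F_\pm(z)=z+O(1/z).$$
Let $g=(F_++F_-)/2$.

Both $F_+$ and $iF_-$ solve the real-linear equation $\db F=\nu\cl{\partial F}$. By (Q3), $aF_++ibF_-$ is injective for all real $(a,b)\ne(0,0)$. Therefore the real part of
$$\frac{F_+(z)-F_+(z')}{F_-(z)-F_-(z')}$$
does not vanish on the connected set $\{z\ne z'\}$. It is positive near infinity, hence everywhere. Let $z'\to z$ at a point of differentiability and average over all directions. This gives
$$0\le\re\big(\partial F_+\cl{\partial F_-}+\db F_+\cl{\db F_-}\big)=(1-\nu^2)\re\big(\partial F_+\cl{\partial F_-}\big).$$
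Consequently $|\db g|=\nu|\partial F_+-\partial F_-|/2\le\nu|\partial g|$, and $g$ is $K(L,\eta)$-quasiconformal.

Write $F_+=u+i\tilde u$. The equation says that $\tilde u_y=\sigma u_x$ and $\tilde u_x=-\sigma u_y$, so $\operatorname{div}(\sigma\nabla u)=0$. Let $u_0=2\re\chi$ on $\cl\D$ and $u_0=\re(z+1/z)$ on $\D^*$. This function is Lipschitz, and on $\D^*$ it is harmonic with zero normal derivative along $\partial\D$. Thus $v=u-u_0$ satisfies
$$\int_\C\sigma\nabla v\cdot\nabla\varphi=-\int_\D\sigma\nabla u_0\cdot\nabla\varphi$$
for compactly supported $\varphi\in W^{1,2}$. As $v=O(|z|^{-1})$ and $\nabla v=O(|z|^{-2})$, we may take $\varphi=v$. The Cauchy--Schwarz inequality gives $\int_\C\sigma|\nabla v|^2\le\int_\D\sigma|\nabla u_0|^2\le C\eta$. Since $\sigma=1$ and $\db F_+=0$ on $U\cup\D^*$, we obtain
$$\int_U|\partial F_+|^2+\int_{\D^*}|F_+'-(1-z^{-2})|^2\le C\eta.$$
The same argument with $\im F_-$, $2\im\chi$ and $\im(z-1/z)$ gives this bound for $F_-$, with $1+z^{-2}$ in place of $1-z^{-2}$. Averaging proves the lemma.
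\end{proof}

We now use this to shrink a thin set inside one square without moving the boundary of the square.

\begin{lemma}\label{square}
There is an absolute constant $K_0$ with the following property. Let $X$ be $(p,q)$-thin and let $\delta>0$. Then there is $K_1$ such that every dyadic square $P$ with $\ell(P)\le1$ admits a cover $\cQ(P)$ of $X\cap P$ by subsquares, numbers $b_Q>0$, and a $K_1$-quasiconformal map $G_P$ of $\C$ with these properties:
\begin{enumerate}
\item[(i)] $G_P$ is the identity off $P$;
\item[(ii)] on each $Q\in\cQ(P)$, the map $G_P/b_Q$ is $K_0$-quasiconformal and $K_0$-bi-Lipschitz;
\item[(iii)] $\sum_{Q\in\cQ(P)}(b_Q\ell(Q)/\ell(P))^q\,\Phi_P(Q)\le\delta$.
\end{enumerate}
If $X$ is uniformly thin, then $\ell(Q)/\ell(P)$ has a positive lower bound independent of $P$ and $Q$.
\end{lemma}

\begin{proof}
Normalize so that $P=[0,1)^2$ and $\Phi(P)=1$. Let $t$ be a small power of $2$, and put
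$$\eta=t^{2-p},\qquad w=\eta^{1/4},\qquad S=[w,1-w]^2.$$
Note that $t\le\eta\le w$. Implicit constants below do not depend on $t$ or $P$.

\emph{The cover.} Let $\cV$ consist of the maximal dyadic squares $W\subset P$ for which $\ell(W)\le t$ or $9W\cap\partial S=\emptyset$. These squares partition $P$, and $O(1/\ell)$ of them have side $\ell$. Also $\ell(W)\approx t+\dist(z,\partial S)$ for $z\in5W$, so the squares $5W$ have bounded overlap, and any two that meet have comparable sizes. Call $W$ \emph{inner} if $9W$ lies in the interior of $S$, and \emph{outer} otherwise. An outer square has side at most $w$, and $3W\cap S$ lies within $O(t)$ of $\partial S$.

For inner $W$, take $\cC_W$ and $\chi_W$ from (T2) with $s=t/\ell(W)$. For outer $W$, let $\cC_W$ be the cover of $X\cap5W$ by squares of side $\ell(W)$, and let $\chi_W$ be a $1/\ell(W)$-Lipschitz cutoff. Subdivide the squares of all these covers a fixed large number of times, discarding those that miss $X$. This changes only the constants in (T2).

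For $x\in X\cap P$, let $Q(x)$ be the smallest square containing $x$ that belongs to some $\cC_W$. Let $\cQ=\cQ(P)$ consist of the maximal squares among the $Q(x)$. Because of the subdivision, $Q(x)$ is much smaller than the square of $\cV$ containing $x$. So if $3Q(x)$ meets $3W$ for some $W\in\cV$, then $x\in5W$. Hence
\begin{equation}\label{refine}
\text{if $Q\in\cQ$ and $3Q\cap3W\ne\emptyset$, then $Q$ lies in a square of $\cC_W$.}
\end{equation}
Each square of $\cQ$ belongs to some $\cC_W$, which gives the last assertion of the lemma. By \eqref{weight}, (T2) and $p-\gamma\tau>1$, it also gives
\begin{equation}\label{count}
\sum_{Q\in\cQ}\Phi(Q)^\tau\lesssim\sum_{W\in\cV}\ell(W)^{-\gamma\tau}(\ell(W)/t)^p\lesssim t^{-p}.
\end{equation}

\emph{The test function.} Let $\zeta_W(z)$ be the center of $W$ if $W$ is inner, and let $\zeta_W(z)=z$ if $W$ is outer. On $S$ define
$$\chi=\sum_{W\in\cV}\zeta_W\chi_W\Big/\sum_{W\in\cV}\chi_W.$$
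Then $\chi(z)=z$ on $\partial S$. The denominator is at least $1$, and $|\zeta_W-\chi|\lesssim\ell(W)$ on $3W\cap S$. Therefore
$$|\nabla\chi|\lesssim\sum_{W\text{ inner}}\ell(W)|\nabla\chi_W|+\sum_{W\text{ outer}}1_{3W}.$$
In particular, the Lipschitz constant of $\chi$ is bounded in terms of $t$. Let $U=S\cap\bigcup_\cQ3Q$. By \eqref{refine}, (T2) and $p>1$,
$$\int_U|\nabla\chi|^2\lesssim\sum_{W\text{ inner}}\ell(W)^2(t/\ell(W))^{2-p}+t\lesssim\eta.$$

\emph{The map.} Let $\phi$ be the bi-Lipschitz map of $\C$ that takes $S$ onto $\cl\D$ by translating the center of $S$ to $0$ and rescaling each ray linearly. Then $\phi(P)\supset\cl B(0,1+2w)$. Apply Lemma \ref{schiffer} to $\phi(U)$ and $\phi\circ\chi\circ\phi^{-1}$ to obtain $g$. On $\D^*$ we have $g(z)=z+\sum_{n\geq1}c_nz^{-n}$, where $\pi\sum n|c_n|^2=\int_{\D^*}|g'-1|^2\lesssim\eta$. So for $|z|\ge1+w$,
$$|g(z)-z|\lesssim(\eta/w)^{1/2}=w^{3/2},\qquad|g'(z)-1|\lesssim\eta^{1/2}/w=w.$$
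Multiplying $g(z)-z$ by a radial bump function, we get a map $\tilde g$ that equals $g$ for $|z|\le1+w$, equals the identity for $|z|\ge1+2w$, and has derivative $I+O(w^{1/2})$ in between. For small $t$ it is quasiconformal by (Q3). Put $G_P=\phi^{-1}\circ\tilde g\circ\phi$. Then (i) holds, and the dilatation of $G_P$ is bounded in terms of $t$.

Let $Q\in\cQ$. Since $3Q\subset U\cup(\C\setminus S)$, the map $g$ is conformal on the interior of $\phi(3Q)$. So the dilatation of $G_P$ on $3Q$ is bounded by an absolute constant. By Koebe's distortion theorem, $|g'|$ is comparable to a constant $b_Q$ on $\phi(2Q)$. Thus both singular values of $DG_P$ are comparable to $b_Q$ on $2Q$. This gives the upper Lipschitz bound in (ii). The lower bound follows from (Q1) by comparing the areas of disks with the areas of their images.

Finally, $(b_Q\ell(Q))^2\approx\int_{\phi(Q)}|g'|^2$. Hence there are $e_Q\ge0$ with $\sum e_Q^2\lesssim\eta$ such that $b_Q\ell(Q)\lesssim e_Q$ if $Q\subset S$, and $b_Q\ell(Q)\lesssim e_Q+\ell(Q)$ otherwise. A square $Q\not\subset S$ belongs to $\cC_W$ for an outer $W$. H\"older's inequality and \eqref{count} now give
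$$\sum_{Q\in\cQ}(b_Q\ell(Q))^q\Phi(Q)\lesssim\eta^{q/2}t^{-p(1-q/2)}+\sum_{W\text{ outer}}\ell(W)^{q-\gamma}\lesssim t^{q-p}+w^{q-\gamma-1}.$$
Both exponents are positive, so (iii) holds for small $t$.
\end{proof}

\subsection{Iteration}
If we simply composed the maps $G_P$ over many scales, the factors $K_0$ would accumulate. The next lemma removes them on a set of small area.

\begin{lemma}\label{heal}
For $K\ge1$ and $0<\e<1$ there are $a,C>0$ with the following property. Let $f$ be a quasiconformal map of $\C$ that is $K$-quasiconformal on a bounded open set $V$. Let $E\subset V$ satisfy $|E\cap W|\le a|W|$ for all Whitney squares $W$ of $V$. Then there is a quasiconformal map $\tilde f$ that equals $f$ off $V$, is $2K$-quasiconformal on $V$, is $(1+\e)$-quasiconformal on $E$, and satisfies $\diam\tilde f(W)\le C\diam f(W)$ for all these $W$.
\end{lemma}

\begin{proof}
First consider one Whitney square $W$ and a map $F$ that is $2K$-quasiconformal on $V$, normalized by $\diam F(W)=1$. By (Q1), $F(2W)$ contains the $3c$-neighborhood of $F(W)$ for some $c=c(K)>0$. By (Q2), the set $A=F(E\cap W)$ has area at most $\omega(a)$.

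Let $h(z)=z+O(1/z)$ be the quasiconformal map whose Beltrami coefficient is that of $F^{-1}$ on $A$ and $0$ elsewhere. The Neumann series gives $\|\db h\|_2\lesssim|A|^{1/2}$, so $\|\db h\|_1\lesssim\omega(a)$. By Cauchy's formula, $|h(z)-z|+|h'(z)-1|\lesssim\omega(a)$ at distance at least $c$ from $F(W)$. Cut off $h(z)-z$ between distances $c$ and $2c$ from $F(W)$. For small $a$ this gives a quasiconformal map $\tilde h$. The map $\tilde h\circ F$ equals $F$ off $2W$ and has dilatation $1$ on $E\cap W$. Elsewhere its dilatation exceeds that of $F$ by a factor of at most $1+C\omega(a)$.

Split the Whitney squares into an absolute number $n_0$ of classes, so that the squares $3W$ are disjoint within each class. Starting from $f$, make the above modification at all squares of the first class, then at all squares of the second, and so on. By compactness, each round yields a quasiconformal map. The dilatation bounds hold once $(1+C\omega(a))^{n_0}\le1+\e$. A round does not change the image of $2W$ for any $W$ in its class. By (Q1), it therefore multiplies the diameter of the image of each Whitney square by at most $C(K)$.
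\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thinmap}}]
We may assume that $d=(1+\e)q$ with $0<\e<1$. We construct decreasing open sets $V_n$, with Whitney squares $\cW_n$, and quasiconformal maps $f_n$ that are $2K_0$-quasiconformal on $V_n$. By (T1), $X$ has zero area. Let $V_0$ be a bounded neighborhood of $X$ of area less than $1$, and let $f_0$ be the identity.

Given $V_n$ and $f_n$, take a cover $\cP(W)$ from (T1) for each $W\in\cW_n$. Let $E$ be the union of the squares $3P$ over all these covers. Each Whitney square meets boundedly many of the squares $3W$, all of comparable size. So we can fix the parameter $a$ in (T1), depending only on $\e$, so that Lemma \ref{heal} applies to $f_n$ and $E$ with $K=2K_0$. Let $\tilde f_n$ be the resulting map. Apply Lemma \ref{square} to each $P\in\cP(W)$, with $\delta$ to be chosen below. Put
$$f_{n+1}=\tilde f_n\circ G_P\ \text{ on each }P,\qquad f_{n+1}=\tilde f_n\ \text{ elsewhere.}$$
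Let $\cQ_n$ be the union of the families $\cQ(P)$, and let $V_{n+1}$ be the union of the interiors of the squares in $\cQ_n$.

Then $f_{n+1}$ is $2K_0$-quasiconformal on $V_{n+1}$ and equals $f_n$ off $V_n$. All the maps $f_n$ are $K$-quasiconformal on $\C$ with $K=\max\{4K_0,2K_1\}$. A subsequence converges to a $K$-quasiconformal map $f$, and $f=f_n$ off $V_n$.

For $W\in\cW_n$ put $\cM(W)=(\diam f_n(W))^d\,\Phi(W)$. Let $W'\in\cW_{n+1}$, and let $W'\subset Q\subset P\subset W$ be the squares of the construction that contain it. Since $\tilde f_n$ is $(1+\e)$-quasiconformal on $3P$, fact (Q1) gives
$$(\diam f_{n+1}(W'))^d\le C\,(b_Q\ell(W')/\ell(P))^q\,(\diam f_n(W))^d.$$
The square $Q$ contains $O(2^j)$ squares $W'$ of side $2^{-j}\ell(Q)$, and each has $\Phi(W')\le2^{j\gamma}\Phi(Q)$. Sum first over $W'$, using $q-\gamma>1$, then over $Q$, and then over $P$. We obtain
\begin{equation}\label{half}
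\sum_{W'\in\cW_{n+1},\,W'\subset W}\cM(W')\le C\,\delta\,C(a)\,\cM(W)\le\tfrac12\cM(W).
\end{equation}
Here $C$ and $C(a)$ do not depend on $\delta$ or $K_1$, and we choose $\delta$ so that the last inequality holds.

From now on, constants may depend on $\delta$ and $K$. For $Q\in\cQ_n$, the maps $f$ and $f_{n+1}$ are uniformly quasisymmetric and agree on $\partial Q$. Hence
\begin{equation}\label{compare}
\diam f(R)\approx\diam f_{n+1}(R)\quad\text{for dyadic $R\subset Q$ with $\dist(R,\partial Q)\lesssim\ell(R)$.}
\end{equation}
This applies in particular to the squares of $\cW_{n+1}$.

Only finitely many squares of $\cW_0$ meet $X$, and $\Phi$ is bounded below on squares that meet $X$. So by \eqref{half} and \eqref{compare}, the sum of $(\diam f(W))^d$ over the $W\in\cW_n$ that meet $X$ is $O(2^{-n})$. Thus $\dim_Hf(X\cap\bigcap V_n)\le d$. Every other point of $X$ lies on $\partial Q$ for some $n$ and some $Q\in\cQ_n$. There $f=f_{n+1}$ is H\"older continuous with exponent $1/(1+\e)$, so $\dim_Hf(\partial Q)\le1+\e\le d$. This proves that $\dim_Hf(X)\le d$.

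Now suppose that $X$ is uniformly thin. Let $R$ be a dyadic square contained in a square of $\cW_0$. Its \emph{generation} is the largest $n$ such that $R\subset W$ for some $W\in\cW_n$. Consider the dyadic squares $R'\subset R$ that meet $X$ and either have generation $n$ or belong to $\cW_{n+1}$. The squares of $\cQ_n$ inside $W$ have side comparable to $\ell(W)$. So there are boundedly many of them, and all but boundedly many $R'$ lie in one of them.

The squares $R'$ lying in a given $Q\in\cQ_n$ satisfy $\dist(R',\partial Q)\lesssim\ell(R')$. Hence $O(2^j)$ of them have side $2^{-j}\ell(R\cap Q)$. For these, \eqref{compare}, Lemma \ref{square}(ii) and (Q1) give
$$(\diam f(R'))^d\lesssim2^{-jq}(\diam f(R\cap Q))^d.$$
Therefore $\sum_{R'}(\diam f(R'))^d\lesssim(\diam f(R))^d$. Apply this also to the squares of $\cW_{n+1},\cW_{n+2},\ldots$ that lie in $R$ and meet $X$, and sum using \eqref{half}. This gives
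$$\sum_{R'\subset R,\ R'\cap X\ne\emptyset}(\diam f(R'))^d\lesssim(\diam f(R))^d,$$
where the sum now runs over dyadic squares of all generations.

For $r<\diam f(R)$, the maximal squares in this sum with $\diam f(R')\le r$ have $\diam f(R')\approx r$, by quasisymmetry. So there are $O((\diam f(R)/r)^d)$ of them, and their images cover $f(X\cap R)$. Every small disk centered on $f(X)$ is covered by four sets $f(R)$ of comparable diameter. Hence $\dim_Af(X)\le d$.
\end{proof}

\subsection{Ahlfors regular metrics}

\begin{prop}\label{ARthin}
Let $X\subset\C$ be compact, with $\diam X\ge100$, and quasisymmetrically equivalent to an Ahlfors $p$-regular space, where $1<p<2$. Then $X$ is uniformly $(p,q)$-thin for all $q\in(p,2)$.
\end{prop}

\begin{proof}
By \eqref{porous}, $X$ is porous. So every dyadic square has a dyadic subsquare of fixed relative size that misses $X$. Iterating this gives (T1).

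Let $\theta$ be the Ahlfors regular metric, carried back to $X$, and let $\mu$ be its measure. Balls below are Euclidean. Quasisymmetry gives $\theta(x,y)^p\approx\mu(B(x,|x-y|))$ for distinct $x,y\in X$. The measure $\mu$ is doubling on $X$, and $X$ is uniformly perfect. So there is $c>0$ with
\begin{equation}\label{reverse}
\mu(B(x,r))\lesssim(r/r')^c\mu(B(x,r'))\qquad(x\in X,\ 0<r\le r'\le100).
\end{equation}

To prove (T2), we may assume that $5W$ meets $X$. Let $\cC$ consist of the maximal dyadic squares $Q$ that meet $X\cap5W$ and satisfy $\ell(Q)\le\ell(W)/100$ and $\mu(3Q)\le s^p\mu(7W)$. By doubling, $\mu(3Q)\approx s^p\mu(7W)$ for $Q\in\cC$. Then \eqref{reverse} shows that $\ell(Q)\ge c(s)\ell(W)$, and that $\ell(Q)\approx\ell(Q')$ whenever $7Q$ meets $7Q'$. So the squares $7Q$ have bounded overlap, and $\#\cC\lesssim s^{-p}$.

Let $\beta$ be a path in $\bigcup_\cC5Q$ from $W$ to $\partial(3W)$. Its endpoints are joined by a chain of distinct squares $\cl{5Q_1},\ldots,\cl{5Q_n}$, all meeting $\beta$. Choose $x_i\in X\cap Q_i$. Then $\theta(x_i,x_{i+1})\lesssim s\mu(7W)^{1/p}$. On the other hand $|x_1-x_n|\ge\ell(W)/2$, so $\theta(x_1,x_n)\gtrsim\mu(7W)^{1/p}$. Thus $n\gtrsim1/s$. Since $\beta$ has length at least $\ell(Q_i)$ in $7Q_i$, Lemma \ref{cutoff} applies to
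$$\rho=Cs\sum_{Q\in\cC}\ell(Q)^{-1}1_{7Q}$$
for a suitable constant $C$. Finally, $\int\rho^2\lesssim s^2\,\#\cC\lesssim s^{2-p}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{planar}}]
For each $f$ we have $\Cdim_{\AR}(X)=\Cdim_{\AR}(f(X))\le\dim_Af(X)\leq 2$. This gives one inequality and settles the case $\Cdim_{\AR}(X)=2$.

Suppose that $1\le\Cdim_{\AR}(X)<p<2$. Raising a suitable metric to a power less than $1$ shows that $X$ is quasisymmetrically equivalent to an Ahlfors $p$-regular space. After rescaling $X$, Proposition \ref{ARthin} and Theorem \ref{thinmap} show that the infimum is at most $p$.

If $\Cdim_{\AR}(X)<1$, then $X$ is uniformly disconnected; see the last paragraph of the proof of \cite[Theorem 1.4]{Kin}. MacManus \cite{Mac} proved that every compact, uniformly perfect, uniformly disconnected planar set with more than one point is the image of the middle-thirds Cantor set under a quasiconformal map of $\C$. This applies to $X$ and also to self-similar Cantor sets of arbitrarily small dimension. So the infimum is $0$.
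\end{proof}

\section{Conformal dimension of boundaries of H\"older domains}\label{holdersec}

In this section we prove Theorem \ref{accthin}. Let $X$ be accessible with constant $H$. Fix $1<p<q<2$, let $\tau=2/(2-q)$, and put
$$\gamma=\frac{p-1}{2\tau},\qquad\alpha=\frac{\gamma}{12H},\qquad M=2^m,\qquad T=m^3,$$
where the integer $m\ge10$ will be chosen large in terms of $H$, $p$ and $q$.

For $r>0$, let $E(r)$ be the set of $x\in X$ for which the annulus $\{r\le|z-x|\le Mr/10\}$ is crossed by a path of cost at most $T$. Let $Q$ be a dyadic square that meets $X$. We call $Q$ \emph{hidden} if it misses $E(\ell(Q))$, and \emph{solid} if every point of $3Q$ is within $\alpha\ell(Q)$ of $X$. We call it \emph{porous} if it is not solid.

\subsection{The weight}
For a dyadic square $Q$, let $n_s(Q)$ and $n_h(Q)$ be the numbers of solid and of hidden squares of side at most $1$ that contain $Q$. If $Q$ meets $X$ and has side $2^{-n}$, then
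\begin{equation}\label{rare}
n_s(Q)\le2\alpha H(n+1),\qquad n_h(Q)\le m+H(n+1)/m^2.
\end{equation}
To see this, take $x\in X\cap Q$ and a path of cost at most $H(n+1)$ from $\cl B(x,2^{-n-1})$ to $\C\setminus B(x,1)$. A solid square of side $r$ containing $Q$ forces a cost of at least $1/(2\alpha)$ in $\{r/2<|z-x|<r\}$, and these annuli are disjoint. A hidden square of side $r\le1/M$ containing $Q$ forces a cost of at least $T$ in $\{r\le|z-x|\le Mr/10\}$, and each point lies in at most $m$ of these annuli.

If $Q$ is porous, then $5Q$ contains a disk of radius $\alpha\ell(Q)/2$ on which $\alpha\ell(Q)/2\le\dist(\cdot,X)\le4\ell(Q)$. The overlap of these disks is bounded in terms of $\alpha$. So there is an integer $N=N(\alpha)$ such that, for every dyadic $W$,
\begin{equation}\label{carleson}
\sum_{Q\subset W,\ Q\text{ porous}}|Q|\le N|W|/2.
\end{equation}
Define
$$\Phi(Q)=\ell(Q)^{-\gamma}\,8^{-n_s(Q)}\,M^{-(3N+1)n_h(Q)}.$$
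This is a weight. We require $m\ge2(3N+1)H/\gamma$. Then \eqref{rare} gives $\log_2\Phi(Q)\ge-\gamma-(3N+1)m^2$ for all squares that meet $X$.

The next lemma gives (T1). It is a weighted form of the usual estimate for mean porous sets; compare \cite{KR}.

\begin{lemma}\label{sparse}
For each dyadic $W$ with $\ell(W)\le1$ and each integer $j\ge0$, there is a cover $\cP(W,j)$ of $X\cap W$ by subsquares of total area at most $2^{-j}|W|$ such that
$$\sum_{P\in\cP(W,j)}\Phi_W(P)^{\tau'}\le8^{Nj}\qquad\text{for }1\le\tau'\le\tau.$$
\end{lemma}

\begin{proof}
Take the maximal dyadic squares $P\subset W$ that meet $X$ and for which $Nj$ of the dyadic squares $Q$ with $P\subset Q\subsetneq W$ are porous. Since $2\alpha H<1$, they form a finite cover by \eqref{rare}. The area bound for $j=1$ follows from \eqref{carleson}, and the general case follows by induction. If $i=n_s(P)-n_s(W)$, then $\ell(W)/\ell(P)=2^{Nj+i}$. As $\gamma\tau\le1$,
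$$\Phi_W(P)^{\tau'}\le2^{Nj+i}\,8^{-i}=8^{Nj}|P|/|W|.$$
Now sum over $P$.
\end{proof}

\subsection{Fences}
The \emph{size} of a set will mean its diameter in the maximum norm. Put $\xi=e^{-T}/(40T)$. The next lemma is the geometric heart of the proof. Among the $M^2$ squares of one block, it singles out only about $M$ that are not hidden, and yet paths near $X$ cannot avoid the marked squares.

\begin{lemma}\label{fence}
For each power $r$ of $2$, one can mark some dyadic squares of side $r$ so that the following hold, with $C$ an absolute constant.
\begin{enumerate}
\item[(i)] Every path of size at least $Mr$ in $\{\dist(\cdot,X)<\xi r\}$ meets at least $M/20$ marked squares.
\item[(ii)] A dyadic square $P$ of side $Mr$ contains at most $CMT^2$ dyadic squares $Q$ of side $r$ such that $Q$ meets $E(r)$ and $5Q$ contains a marked square.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and write $E=E(1)$. For $x\in E$, take a path of cost at most $T$ that crosses $\{1\le|z-x|\le M/10\}$ and stays in it. Its length is at least $M/20$, so it contains a point at distance at least $M/(20T)$ from $X$. Along the path, $\log\dist(\cdot,X)$ varies by at most $T$. Join that point by a segment to a nearest point $v(x)$ of the lattice $\frac{M}{40T}\mathbb Z^2$. We obtain a path $\beta_x\subset\cl B(x,M/8)$ from $\cl B(x,1)$ to $v(x)$ with $\dist(\beta_x,X)\ge\xi$.

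Call a dyadic unit square $Q$ \emph{near} if $5Q$ meets $E$. For each near square choose $x_Q\in5Q\cap E$, and call $v(x_Q)$ the \emph{label} of $Q$. Let $\beta_Q$ be the path that runs along a segment from the center of $Q$ to the initial point of $\beta_{x_Q}$ and then follows $\beta_{x_Q}$. The segment lies in $9Q$.

Fix a column of unit squares. It contains finitely many near squares. Let $Q_1$ be the lowest one, and let $Q_1'$ be the highest one with the same label. Let $Q_2$ be the next near square above $Q_1'$, let $Q_2'$ be the highest one with the label of $Q_2$, and so on. Call the squares $Q_i,Q_i'$ the \emph{gates} of the column. Each label is carried by at most two of them.

In the center line of the column, replace the piece between the centers of $Q_i$ and $Q_i'$ by $\beta_{Q_i}$ followed by the reverse of $\beta_{Q_i'}$, for each $i$. We call the resulting path the \emph{fence} of the column. It stays at distance less than $M/4$ from the center line and agrees with that line outside a bounded set. Define the gates and fences of rows in the same way. Mark all unit squares that are not near, and all unit squares that lie in $9Q$ for some gate $Q$.

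Let $\beta$ be a path as in (i). By symmetry we may assume that its projection to the real axis contains an interval $[a,a+M]$. At least $M/2-1$ columns have their center line over $[a+M/4,a+3M/4]$. The fence of each such column separates $\{\re z\le a\}$ from $\{\re z\ge a+M\}$, so $\beta$ meets it. But $\beta$ misses all the paths $\beta_x$. So it meets either a square of the column that is not near, or $9Q$ for a gate $Q$ of the column. A marked square accounts in this way for at most $9$ columns, and $(M/2-1)/9\ge M/20$. This proves (i).

Let $Q$ be as in (ii). All unit squares in $5Q$ are near, so $Q\subset13Q'$ for some gate $Q'$. This gate lies in $3P$, and its label lies in $5P$. There are $O(T^2)$ lattice points in $5P$, and $6M$ rows and columns meet $3P$. So there are $O(MT^2)$ such gates.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{accthin}}]
It remains to verify (T2). Fix $W$ and $s$. Choose $k\ge1$ with $M^{-k}<s\le M^{1-k}$, and put $r_j=M^{-j}\ell(W)$. Below, $C$ denotes absolute constants, and $C_M$ denotes constants that may depend on $M$ but not on $W$ or $s$.

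\emph{The cover.} Let $\cA_0$ consist of the $25$ dyadic squares of side $r_0$ in $5W$. For $1\le j\le k$, subdivide the squares of $\cA_{j-1}$ into squares $Q$ of side $r_j$. Put $Q$ in $\cA_j$ if $5Q$ contains a marked square of side $r_j$. Otherwise say that $Q$ \emph{stops} at stage $j$. Let $A_j$ be the union of $\cA_j$.

For $Q\in\cA_j$, let $h(Q)$ be the number of hidden squares of $\cA_1\cup\dots\cup\cA_j$ that contain $Q$. A square of $\cA_{j-1}$ contains at most $M^2$ hidden squares of $\cA_j$. By Lemma \ref{fence}(ii), it contains at most $CMT^2$ other squares of $\cA_j$ that meet $X$. By induction,
\begin{equation}\label{skeleton}
\sum_{Q\in\cA_j,\ Q\cap X\ne\emptyset}M^{-h(Q)}\le25\,(CMT^2)^j.
\end{equation}

The stopped squares and the squares of $\cA_k$ partition $5W$. Subdivide each of them into dyadic squares whose relative side is a fixed power of $2$ in $(\xi/20,\xi/10]$. Keep those that meet $X$, and call this cover $\cC^*$. Next, replace each $Q\in\cC^*$ that lies in a square $Q'\in\cA_k$ by the family $\cP(Q,mh(Q'))$ of Lemma \ref{sparse}. Call the resulting cover $\cC$.

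This replacement multiplies area by at most $M^{-h(Q')}$, and it multiplies the sum of $\Phi_W^\tau$ by at most $M^{3Nh(Q')}$. For $Q\in\cA_j$ we have $\Phi_W(Q)^\tau\le M^{\gamma\tau j}M^{-(3N+1)h(Q)}$. So \eqref{weight} and \eqref{skeleton} give
\begin{equation}\label{T2a}
\sum_{Q\in\cC}\Phi_W(Q)^\tau\le C_M\sum_{j=0}^k\big(CT^2M^{1+\gamma\tau}\big)^j.
\end{equation}

\emph{The cutoff.} Let $U^*=\bigcup_{\cC^*}5Q$ and
$$Y_j=\{z:\dist(z,\C\setminus A_i)\ge r_i/2\text{ for }0\le i\le j\}.$$
If $Q\in\cC^*$ lies in a square that stops at stage $i$, then $5Q$ misses $Y_i$. So for $j<k$, every point of $U^*\cap Y_j$ lies in $5Q$ for some $Q\in\cC^*$ of side at most $\xi r_{j+1}/10$. Hence
\begin{equation}\label{close}
U^*\cap Y_j\subset\{\dist(\cdot,X)<\xi r_{j+1}\}\qquad(j<k).
\end{equation}

We claim that every path $\beta\subset U^*\cap Y_j$ of size at least $r_j$ satisfies
$$\mathcal H^1(\beta\cap Y_k)\ge500^{j-k}r_j.$$
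This is clear for $j=k$. Let $j<k$ and assume the claim for $j+1$. By \eqref{close} and Lemma \ref{fence}(i), $\beta$ meets at least $M/20$ marked squares $R$ of side $r_{j+1}$. For each of them, $\beta$ has a sub-path $\beta_R\subset\cl{3R}$ of size at least $r_{j+1}$. The $r_{j+1}/2$-neighborhood of $\beta_R$ lies in $5R\cap A_j$, which is contained in $A_{j+1}$. So $\beta_R\subset Y_{j+1}$. Each point lies on at most $25$ of the paths $\beta_R$. Therefore
$$\mathcal H^1(\beta\cap Y_k)\ge\frac1{25}\cdot\frac M{20}\cdot500^{j+1-k}r_{j+1}=500^{j-k}r_j,$$
which proves the claim.

Since $\cl{3W}\subset Y_0$, the case $j=0$ lets us apply Lemma \ref{cutoff} to $\cC^*$ and $\rho=500^kr_0^{-1}1_{Y_k}$. We get a cutoff $\chi$ for $W$ that is $L(s)/\ell(W)$-Lipschitz. The set $\bigcup_\cC3Q$ is contained in $\bigcup_{\cC^*}3Q$, and $3Q$ can meet $Y_k$ only if $Q\subset A_k$. So \eqref{skeleton} gives
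\begin{equation}\label{T2b}
\int_{\bigcup_\cC3Q}|\nabla\chi|^2\le\frac{500^{2k}}{r_0^2}\sum_{Q'\in\cA_k,\ Q'\cap X\neq\emptyset}9M^{-h(Q')}r_k^2\le C\Big(\frac{CT^2}M\Big)^k.
\end{equation}

Finally, choose $m$ so large that $CT^2=Cm^6\le M^{(p-1)/2}$ for the constants in \eqref{T2a} and \eqref{T2b}. Since $\gamma\tau=(p-1)/2$, the right side of \eqref{T2a} is at most $C_MM^{kp}\le C_Ms^{-p}$. The right side of \eqref{T2b} is at most $CM^{-k(2-p)}\le Cs^{2-p}$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{SLE traces and some non-H\"older domains}\label{examples}

\begin{proof}[\textbf{Proof of Theorem \ref{sle}}]
Let $\mathbb H$ be the upper half-plane, and let $F\colon\mathbb H\to\mathbb H\setminus\Gamma$ be the inverse Loewner map at time $1$. By \cite{RS}, almost surely $\Gamma$ is an arc and $F$ is H\"older continuous on bounded sets, say with exponent $c>0$. Each $x\in\Gamma$ equals $F(u)$ for some $u$ in a fixed bounded interval. Choose $y_0$ so that $\dist(F(u+iy_0),\Gamma)\geq1$ for all such $u$. By Koebe's theorem, the image of the segment from $u+iy_0$ to $u+iy$ has cost at most $4\log(y_0/y)$. It ends within $Cy^c$ of $x$. So $\Gamma$ is accessible, and $\Cdim(\Gamma)\le1$ by Theorems \ref{thinmap} and \ref{accthin}. Equality holds because $\Gamma$ is an arc.

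By \eqref{porous}, it remains to show that $\Gamma$ is almost surely not porous. Fix a small $\e>0$. Take a smooth slit in $\mathbb H$, starting at $0$, that passes within $\e$ of every point of $B(2i,1)$. It is generated by a continuous driving function on some interval $[0,t_0]$. Uniform convergence of driving functions implies Carath\'eodory convergence of the slit domains, and every boundary point of the limit domain is a limit of boundary points. Since Wiener measure has full support, the $\SLE_\kappa$ trace up to time $t_0$ has positive probability of passing within $2\e$ of every point of $B(2i,1)$.

The copy of this event scaled by $2^{-n}$ has the same probability and depends only on times up to $4^{-n}t_0$. By Blumenthal's zero-one law, infinitely many of these events occur almost surely. Letting $\e\to0$ along a sequence finishes the proof.
\end{proof}

For Theorem \ref{sharp} we use a result of Hakobyan \cite{Hak}. Let $E\subset[0,1]$ be the Cantor set obtained by removing, at step $n$, the middle fraction $c_n\in(0,1/3]$ of each remaining interval. If $c_n\to0$ and $\sum c_n=\infty$, then $\dim_HE=1$ and
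$$\Cdim(E\times F)=\dim_H(E\times F)=1+\dim_HF$$
for every non-empty compact set $F\subset\R$.

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}}]
Put $\omega_j=\inf_{t\ge j/2}\psi(t)/t$ and
$$1/c_j=\max\{3,\min\{j,\omega_j^{1/2}\}\}.$$
Then $c_j$ decreases to $0$ and $\sum c_j=\infty$. Let $E$ be the corresponding Cantor set, and let $F\subset E$ be compact with $\dim_HF=D-1$. Put $X=E\times F$ and $G=(-1,2)^2\setminus X$. The domain $G$ is bounded, so we may use Euclidean distances.

Let $\ell_n\leq 2^{-n}$ be the length of the intervals left after step $n$. For large $j$, let $n$ be the largest index with $\ell_{n-1}\ge2^{2-j}/c_j$. Then $n\le j$, so all gaps removed in the first $n$ steps have length at least $c_j\ell_{n-1}\ge2^{2-j}$. Also $\ell_n<2^{2-j}/c_j$. Thus every real number is within $5\cdot2^{-j}/c_j$ of a point whose distance from $E$, and hence from $F$, is at least $2^{1-j}$.

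Suppose that $z$ is close to $X$ and that one of its coordinates is at distance at least $2^{-j}$ from the corresponding factor of $X$. Move the other coordinate until its distance from its own factor is at least $2^{1-j}$. This takes quasi-hyperbolic length at most $5/c_j$. Repeat with $j-1,j-2,\ldots$, down to a fixed large index. Since $\sum j2^{-j}$ converges, the path stays close to $X$, and it ends in a fixed compact subset of $G$. Points close to the outer square reach such a compact set along segments. Therefore, for a fixed $z_0\in G$ and all $j\geq1$,
\begin{equation}\label{growth}
k_G(z_0,z)\le Cj/c_j\qquad\text{whenever }\delta_G(z)\ge2^{1-j}.
\end{equation}

We now make $G$ simply connected, in the spirit of \cite{Jon}. Join two Whitney squares of $G$ by an edge if their boundaries share a segment. Take a spanning tree that preserves graph distances to a root square, and let $z_0$ be the center of the root. Let $\Omega$ be the union of the interiors of all Whitney squares and the open shared segments that correspond to edges of the tree. Then $\Omega$ is a simply connected domain. Its boundary is the union of $X$ and countably many segments, so
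$$D=\Cdim(X)\le\Cdim(\partial\Omega)\le\dim_H\partial\Omega=D.$$

Let $z\in\Omega$ lie in the Whitney square $W$. The distance from $W$ to the root in the tree is $O(1+k_G(z_0,z))$. The centers of squares adjacent in the tree are at bounded $k_\Omega$-distance. The segment from the center of $W$ to $z$ has $k_\Omega$-length $O(1+\log(1/\delta_\Omega(z)))$. Since $\delta_\Omega\le\delta_G$, the estimate \eqref{growth} also holds for $\Omega$, with a larger constant. If $t=\log(1/\delta_\Omega(z))$ is large, we may take $j=\lfloor2t\rfloor$, and we get
$$k_\Omega(z_0,z)\le Ct\,\omega_j^{1/2}\le Ct\,(\psi(t)/t)^{1/2}\le\psi(t).\qedhere$$
\end{proof}

Two natural cases are not covered by our arguments. The complement of an $\SLE_4$ trace is not a H\"older domain, and Proposition \ref{ARthin} needs uniform control of the metric at all scales.

\begin{question}
Does the $\SLE_4$ trace have conformal dimension $1$ almost surely?
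\end{question}

\begin{question}
Is $\Cdim(X)$ equal to the infimum of $\dim_Hf(X)$ over quasiconformal maps $f$ of $\C$, for every compact set $X\subset\C$?
\end{question}

\end{document}
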